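\documentclass[12pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm,a4}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremSR}{Theorem (Siegel \cite{Siegel}, Rogers \cite{Rogers})}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{problem}{Problem}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\ve}{\varepsilon}
\begin{document}

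\title{\Large\bf The almost sure size of the lattice point\\ remainder of a polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\footnotesize
Let $P$ be a convex polytope in $\R^d$, $d\ge3$, with the origin in its interior, and let $\Gamma$ be a lattice. Skriganov proved in 1998 that for almost every rotation of $\Gamma$ the error in counting the lattice points in $tP$ is $O((\log t)^{d-1+\ve})$. We find the true size of this error by proving two results. The first is a Khintchine type law: for non-decreasing $\varphi$, the error is almost surely $O((\log t)^{d-1}\varphi(\log\log t))$ if and only if $\sum 1/\varphi(n)$ converges. The second is that the largest error up to $T$ is almost surely at least a constant times $(\log T)^{d-1}\log\log T$ for \emph{all} large $T$, and has exactly this order at most scales. The upper and the lower bounds hold for all translates of $tP$ at once.
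\end{abstract}

\tableofcontents

\part{\Large The problem and the results}

\section*{Notation}

We write $a\ll b$ or $a=O(b)$ when $|a|\le Cb$ for some constant $C>0$, and $a\asymp b$ when $a\ll b\ll a$. Vectors are columns, $|\xi|$ is the Euclidean length, and $\|\cdot\|$ is the Hilbert--Schmidt norm of a matrix. We put
$$
e(x):=e^{2\pi ix},\qquad \widehat g(\xi):=\int g(z)e(\xi\cdot z)\,dz,\qquad \Nm(\xi):=|\xi_1\cdots\xi_d|\,.
$$
A lattice is \emph{unimodular} if it has covolume one, and $\Gamma^*$ is the lattice dual to $\Gamma$. A non-zero lattice vector is \emph{primitive} if it is not $n$ times a lattice vector with $n\ge2$. On $\SO(d)$, `almost every' refers to the Haar probability measure.

\section{Lattice points in dilated polytopes}

\subsection{Background}

Let $P\subset\R^d$ be a convex polytope containing the origin in its interior and let $\Gamma\subset\R^d$ be a lattice. After rescaling, we may suppose that $\Gamma$ is unimodular. For $\rho\in\SO(d)$, $t\ge1$ and $y\in\R^d$, consider the remainder
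$$
E_\rho(t,y):=\#\big((tP+y)\cap\rho\Gamma\big)-t^d\vol P\,.
$$
We measure its growth by
$$
R_\rho^+(T):=\sup_{y\in\R^d}\ \sup_{1\le t\le T}|E_\rho(t,y)|\qquad\text{and}\qquad
R_\rho^-(T):=\inf_{y\in\R^d}\ \sup_{1\le t\le T}|E_\rho(t,y)|\,.
$$
Thus an upper bound for $R_\rho^+$, or a lower bound for $R_\rho^-$, applies to every centre $y$.

If a facet of $P$ is parallel to a lattice hyperplane, the remainder can be of order $t^{d-1}$. In other positions it may be far smaller. Hardy and Littlewood \cite{HL} and Ostrowski \cite{Ostrowski} showed that it is $O(\log t)$ for a right-angled triangle with badly approximable slope. Khintchine \cite{Kh23} showed that it is $O((\log t)^{1+\ve})$ for almost every rotation of a polygon. In the plane the problem is governed by sums of partial quotients, as is the discrepancy of the sequence $n\alpha$ modulo one. For the latter, Khintchine's work \cite{Kh23,Kh24} gives the almost sure bound $O(\log N\,\varphi(\log\log N))$, with $\varphi$ non-decreasing, precisely when
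\begin{equation}\label{sum}
\sum_{n=1}^\infty\frac1{\varphi(n)}
\end{equation}
converges. Kesten \cite{Kesten} found that the typical size is $\log N\log\log N$.

Continued fractions are not available in higher dimensions. Beck \cite{Beck} nevertheless extended Khintchine's criterion to the discrepancy of Kronecker sequences, and Wu \cite{Wu} has treated the discrepancy of a linear form up to powers of the iterated logarithm. For a general polytope the fundamental result is due to Skriganov \cite{Sk98}. Using ergodic theory on the space of lattices, he proved that for almost every $\rho$ and every $\ve>0$
\begin{equation}\label{skr}
R^+_\rho(T)\ll(\log T)^{d-1+\ve}\,.
\end{equation}
To our knowledge \eqref{skr} has not been improved for general polytopes; it is the bound quoted in the recent account \cite[\S3]{Schlie}. It leaves open the size of the factor hidden in $(\log T)^{\ve}$. For special lattices no such factor is present. Indeed, Skriganov \cite{Sk94} obtained $O((\log T)^{d-1})$ for coordinate boxes and lattices arising from totally real number fields.

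We determine the missing factor for every $P$ and every $\Gamma$. From now on $d\ge3$.

\subsection{Main results and corollaries}

\subsubsection{A Khintchine type law}

\begin{theorem}\label{T1}
Let $\varphi:\R\to(0,\infty)$ be non-decreasing and put
$$
\Phi(T):=(\log T)^{d-1}\,\varphi(\log\log T)\,.
$$
\begin{itemize}
\item[{\rm(i)}] If \eqref{sum} converges, then $R^+_\rho(T)=o(\Phi(T))$ for almost every $\rho$.
\item[{\rm(ii)}] If \eqref{sum} diverges, then $\limsup_{T\to\infty}R_\rho^-(T)/\Phi(T)=\infty$ for almost every $\rho$.
\end{itemize}
\end{theorem}

Since $\Phi$ is eventually increasing and unbounded, and $E_\rho$ is locally bounded, we obtain the following statement about the remainder itself.

\begin{corollary}
For almost every $\rho$ and for every $y\in\R^d$,
$$
\limsup_{t\to\infty}\frac{|E_\rho(t,y)|}{\Phi(t)}=
\begin{cases}0&\text{if \eqref{sum} converges},\\ \infty&\text{if \eqref{sum} diverges}.\end{cases}
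$$
\end{corollary}

\begin{remark}
Hence the factor $(\log T)^\ve$ in \eqref{skr} can be replaced by $(\log\log T)^{1+\ve}$, but not by $\log\log T\,\log\log\log T$. The exceptional set of rotations does not depend on $y$. So the centre cannot be adapted to the rotation in a way that avoids the large values.
\end{remark}

\subsubsection{The remainder at every scale}

Part (ii) of Theorem~\ref{T1} concerns a sparse set of $T$. The next result gives the usual size of the remainder and shows that its running maximum never falls below this size.

\begin{theorem}\label{T2}
There are constants $c_1,c_2>0$, depending only on $P$ and $\Gamma$, such that the following hold for almost every $\rho$.
\begin{itemize}
\item[{\rm(i)}] For all sufficiently large $T$,
$$
R_\rho^-(T)\ \ge\ c_1(\log T)^{d-1}\log\log T\,.
$$
\item[{\rm(ii)}] There is a set $J_\rho\subset\N$ with $\sum_{j\in J_\rho}1/j<\infty$ such that
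$$
R_\rho^+(T)\ \le\ c_2(\log T)^{d-1}\log\log T
$$
for all sufficiently large $T$ with $\lfloor\log\log T\rfloor\notin J_\rho$.
\end{itemize}
\end{theorem}

Theorem~\ref{T1}(i) and Theorem~\ref{T2}(i) together give the following.

\begin{corollary}
For almost every $\rho$, as $T\to\infty$ and uniformly in $y\in\R^d$,
$$
\sup_{1\le t\le T}|E_\rho(t,y)|=(\log T)^{d-1}(\log\log T)^{1+o(1)}\,.
$$
\end{corollary}

\subsubsection{An upper bound valid for every lattice}

Our upper bounds pass through a sum of reciprocals. For $T\ge2$ and a lattice $\Lambda$, let
$$
\Pi_T(\xi):=\prod_{i=1}^d\max\{|\xi_i|,T^{-1}\}\qquad\text{and}\qquad
S(\Lambda,T):=\sum_{\substack{\lambda\in\Lambda\setminus\{0\}\\ \Pi_T(\lambda)\le1}}\frac1{\Pi_T(\lambda)}\,.
$$
This sum is finite and non-decreasing in $T$.

\begin{theorem}\label{T3}
Let $\cU$ be a finite set of unit vectors spanning $\R^d$. There is a finite set $\cA$ of matrices of determinant $\pm1$ with the following property. For every unimodular lattice $\Gamma$, every $T\ge2$ and every convex polytope $K$ of diameter at most $T$ with outer facet normals in $\cU$,
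\begin{equation}\label{det}
\big|\#(K\cap\Gamma)-\vol K\big|\ \ll_{\cU}\ (\log T)^{d-1}+\sum_{A\in\cA}S(A\Gamma^*,2T)\,.
\end{equation}
\end{theorem}

\begin{remark}
Bounding the remainder by a sum over the dual vectors of small norm is an idea of Skriganov \cite{Sk94,Sk98}. Bykovskii \cite{Byk} developed it for boxes and used it to find Korobov lattices with discrepancy $O((\log N)^{d-1}\log\log N)$. Theorem~\ref{T3} is a variant of their estimates, and we prove it directly in the form needed. Because of its uniformity, Theorems~\ref{T1}(i) and~\ref{T2}(ii) hold simultaneously for all polytopes of diameter at most $T$ with facet normals in a given finite set.
\end{remark}

\begin{remark}
For the lower bounds we regard $E_\rho(t,y)$ as a trigonometric series in the single variable $t$. One dual vector of very small norm gives Theorem~\ref{T1}(ii). Theorem~\ref{T2}(i) needs many such vectors, and we bring their contributions into phase with a Riesz product, a device used in discrepancy theory by Hal\'asz \cite{Halasz}. The frequencies of the series are not separated, so the main task is to read off a single coefficient from a range of $t$ of only polynomial length. This is done in \S\ref{isolate}.
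\end{remark}

\subsection{Two problems}

Kesten's theorem suggests the first problem, and the result of \cite{Sk94} suggests the second. Neither is addressed in this paper.

\begin{problem}
Does $R_\rho^+(T)/\big((\log T)^{d-1}\log\log T\big)$ converge in measure to a constant?
\end{problem}

\begin{problem}
Given $P$ and $\Gamma$, is there a rotation $\rho$ with $R_\rho^+(T)\ll(\log T)^{d-1}$? By Theorem~\ref{T2}, such rotations form a null set.
\end{problem}

\part{\Large Techniques and proofs}

\section{Random lattices}

\subsection{Mean values: the essentials}

Let $X$ be the space of unimodular lattices in $\R^d$, and let $m$ be its $\SL_d(\R)$-invariant probability measure. A star on a sum restricts it to primitive vectors.

\begin{theoremSR}
Let $d\ge3$, and let $f$ and $F$ be non-negative Borel functions on $\R^d$ and $\R^d\times\R^d$ respectively. Then
\begin{align}
\int_X\ \sideset{}{^*}\sum_{\lambda\in\Lambda}f(\lambda)\,dm(\Lambda)&=\frac1{\zeta(d)}\int f\,,\label{siegel}\\
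\int_X\ \sideset{}{^*}\sum_{\substack{\lambda,\lambda'\in\Lambda\\ \lambda'\ne\pm\lambda}}F(\lambda,\lambda')\,dm(\Lambda)&=\frac1{\zeta(d)^2}\iint F\,.\label{rogers}
\end{align}
\end{theoremSR}

Following Schmidt \cite{Schmidt}, we use these formulae through variances. Let $f\ge0$ lie in $L^1\cap L^2$. In the second moment of $\sum^*f(\lambda)$, the pairs with $\lambda'\ne\pm\lambda$ contribute exactly the square of the mean. Hence
\begin{equation}\label{var}
\operatorname{Var}\Big(\ \sideset{}{^*}\sum_{\lambda\in\Lambda}f(\lambda)\Big)\le2\int f^2\,.
\end{equation}
Apply \eqref{siegel} and \eqref{var} to $f(n\xi)$ and sum over $n\in\N$, using the triangle inequality in $L^2(m)$. This shows that
\begin{equation}\label{var2}
\sum_{\lambda\in\Lambda\setminus\{0\}}f(\lambda)\quad\text{has mean }\int f\ \text{ and variance at most }\ 2\zeta(d/2)^2\int f^2\,.
\end{equation}

\subsection{From lattices to rotations}

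The rotations of a given lattice form a null subset of $X$. We reach them by the standard use of the Iwasawa decomposition; compare \cite{Sk98}. Let $B\subset\SL_d(\R)$ be the group of lower triangular matrices with positive diagonal. For $g\in B$, the coordinate $(g\xi)_k$ involves only $\xi_1,\dots,\xi_k$. We can therefore fix an open neighbourhood $U$ of the identity in $B$ such that for $b\in U$ and $g=b^{\pm1}$
\begin{equation}\label{distort}
|\xi_1|\le\dots\le|\xi_d|\quad\Longrightarrow\quad 2^{-1/d}|\xi_k|\le|(g\xi)_k|\le2^{1/d}|\xi_k|\quad(1\le k\le d)\,.
\end{equation}

\begin{lemma}\label{transfer}
Let $X_0\subset X$ have full measure, let $\Lambda\in X$ and let $A\in\SL_d(\R)$. Then for almost every $\rho$ there is $b\in U$ with $bA\rho\Lambda\in X_0$.
\end{lemma}

\begin{proof}
The set of $g\in\SL_d(\R)$ with $g\Lambda\notin X_0$ is Haar null. By the Iwasawa decomposition, $(b,\rho)\mapsto bA\rho$ is a diffeomorphism of $B\times\SO(d)$ onto $\SL_d(\R)$. The lemma now follows from Fubini's theorem.
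\end{proof}

\section{Establishing the upper bounds}

\subsection{Counting in an orthant}

\begin{lemma}\label{orthant}
Let $\chi\in C_c^\infty(\R^d)$, let $T\ge2$ be a power of $2$, and let $y\in\R^d$. For each $i$, let $H_i$ be the indicator function of a half-line $(a_i,\infty)$ or $[a_i,\infty)$. Put
$$
F(z):=\chi\Big(\frac{z-y}T\Big)\prod_{i=1}^dH_i(z_i)\,.
$$
Then, for any unimodular lattice $\Gamma$ with dual $\Lambda$,
$$
\Big|\sum_{z\in\Gamma}F(z)-\int F\,\Big|\ \ll_\chi\ (\log T)^{d-1}+S(\Lambda,T)\,.
$$
\end{lemma}

\begin{proof}
For $r=(r_1,\dots,r_d)$ with positive entries, write
$$
V(r):=\prod_{i=1}^d r_i\,,\qquad W_r(\xi):=\prod_{i=1}^d(1+r_i|\xi_i|)\,,\qquad\Theta(r):=\sum_{\lambda\in\Lambda}W_r(\lambda)^{-2}\,.
$$
Let $\cR$ be the set of $r\in(2^\Z)^d$ with all $r_i\le T$ and $V(r)\ge1$. Let $\cR_0$ be the subset on which $V(r)=1$. Since $r_i\ge T^{1-d}$ on $\cR$, we have $\#\cR_0\ll(\log T)^{d-1}$.

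Call a smooth function $G$ an \emph{$r$-bump} if it is supported in an axis-parallel box with sides $O(r_i)$ and satisfies $\partial^\alpha G\ll\prod r_i^{-\alpha_i}$ whenever all $\alpha_i\le4$. Integration by parts gives
\begin{equation}\label{bump}
\widehat G(\xi)\ll V(r)\,W_r(\xi)^{-4}\,.
\end{equation}

\noindent\textbf{Step 1: decomposing $F$.} Fix a smooth $\omega:\R\to[0,1]$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Put $u_T(x):=\omega(x/T)$, and $u_s(x):=\omega(x/s)-\omega(x/2s)$ for dyadic $s<T$.

We expand $H_1,\dots,H_d$ in turn. Suppose that dyadic $r_1,\dots,r_{k-1}\le T$ have been chosen with $r_1\cdots r_{k-1}T^{d-k+1}\ge1$. Let $s:=(r_1\cdots r_{k-1}T^{d-k})^{-1}$, so that $s\le T$. Then
$$
H_k(x)=\sum_{s\le r_k\le T}u_{r_k}(x-a_k)+\Big(H_k(x)-\omega\big(\tfrac{x-a_k}s\big)\Big)\,,
$$
where $r_k$ is dyadic. The bracket is bounded by $1$ and vanishes for $|x-a_k|>s$. We set aside the term of $F$ containing the bracket and continue to expand the other terms.

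After $d$ steps, $F$ is the sum of the functions
$$
F_r(z):=\chi\Big(\frac{z-y}T\Big)\prod_{i=1}^du_{r_i}(z_i-a_i)\qquad(r\in\cR)
$$
and of the terms set aside. Each $F_r$ is an $r$-bump. A term set aside is bounded in modulus by an $r$-bump with $r=(r_1,\dots,r_{k-1},s,T,\dots,T)\in\cR_0$, and each $r\in\cR_0$ occurs at most $d$ times. By \eqref{bump} and Poisson summation, the lattice sums and integrals of these terms total $O(\sum_{r\in\cR_0}\Theta(r))$.

\noindent\textbf{Step 2: the terms $F_r$.} By \eqref{bump} and Poisson summation,
\begin{equation}\label{smoothpart}
\sum_{r\in\cR}\Big|\sum_{z\in\Gamma}F_r(z)-\int F_r\Big|\ \ll\ \sum_{\lambda\ne0}\ \sum_{r\in\cR}V(r)W_r(\lambda)^{-4}\,.
\end{equation}
The sum of $s(1+s|x|)^{-4}$ over dyadic $s\le T$ is $O(\min\{T,|x|^{-1}\})$. So the inner sum on the right is $O(1/\Pi_T(\lambda))$, and the vectors with $\Pi_T(\lambda)\le1$ contribute $O(S(\Lambda,T))$.

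Suppose that $\Pi_T(\lambda)>1$. Since $r_i\le T$, we have $W_r(\lambda)\ge V(r)\Pi_T(\lambda)>V(r)$. Hence
$$
V(r)W_r(\lambda)^{-4}\le V(r)^{-1}W_{r'}(\lambda)^{-2},\qquad\text{where }\ r':=\big(r_1,\dots,r_{d-1},r_d/V(r)\big)\in\cR_0\,.
$$
The pair $(r',V(r))$ determines $r$, and $V(r)\in\{1,2,4,\dots\}$. These vectors therefore contribute $O(\sum_{r\in\cR_0}\Theta(r))$ to \eqref{smoothpart}.

\noindent\textbf{Step 3: summing $\Theta$.} Let $N(r)$ be the number of $\lambda\in\Lambda$ with $r_i|\lambda_i|\le1$ for all $i$. On taking differences, we see that any axis-parallel box with sides $1/r_i$ contains at most $N(r)$ points of $\Lambda$. Tiling $\R^d$ by such boxes gives $\Theta(r)\ll N(r)$.

If $\lambda$ is counted by $N(r)$ with $r\in\cR_0$, then the numbers $r_i\max\{|\lambda_i|,T^{-1}\}$ are at most $1$ and have product $\Pi_T(\lambda)$. Thus $\Pi_T(\lambda)\le1$, and each of these numbers lies in $[\Pi_T(\lambda),1]$. The number of such $r$ is
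$$
\ll\big(1+\log(1/\Pi_T(\lambda))\big)^{d-1}\ll1/\Pi_T(\lambda)\,.
$$
Counting $\lambda=0$ separately, we obtain $\sum_{r\in\cR_0}\Theta(r)\ll\#\cR_0+S(\Lambda,T)$. This proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{T3}}

Replace $T$ by the power of $2$ in $[T,2T)$. Write $K=\{z:\ell_i(z)\ge0\text{ for all }i\}$, where $\ell_i(z)=h_i-u_i\cdot z$ and the $u_i\in\cU$ are distinct. Let $K_i$ be the indicator function of $\{\ell_i\ge0\}$. Fix $y\in K$ and a non-negative $\chi\in C_c^\infty(\R^d)$ equal to $1$ on the unit ball, and put $\chi_T(z):=\chi((z-y)/T)$. The indicator function of $K$ is $\chi_T\prod_iK_i$.

Suppose first that $(u_i)_{i\in I}$ is linearly independent. Complete it to a basis taken from $\cU$. Let $D$ be the matrix whose rows are the negatives of these basis vectors, scaled by a positive number so that $|\det D|=1$. In the coordinates $Dz$, Lemma~\ref{orthant} applies to $\chi_T\prod_{i\in I}K_i$. Here we choose the half-lines for the added coordinates so that they impose no condition on the support of $\chi_T$. The lattice dual to $D\Gamma$ is $(D^{-1})^{\top}\Gamma^*$, and we let $\cA$ consist of all the matrices $(D^{-1})^\top$ that can arise. Then the lattice sum and the integral of $\chi_T\prod_{i\in I}K_i$ differ by at most a constant times the right hand side of \eqref{det}.

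The same holds for open half-spaces. Taking $I=\{i\}$ and subtracting, we see that the sum of $\chi_T$ over the lattice points on the hyperplane $\ell_i=0$ obeys this bound too.

It remains to show that, off these hyperplanes, $\prod_iK_i$ is a combination with bounded coefficients of products over independent sets. If $(u_i)_{i\in I}$ is dependent, there are reals $\alpha_i$ $(i\in I)$, not all zero, such that $\sum\alpha_i\ell_i$ is a non-negative constant. The terms $\alpha_i\ell_i$ with $\alpha_i\neq0$ cannot all be negative. So off the hyperplanes
$$
\prod_{\alpha_i>0}(1-K_i)\prod_{\alpha_i\le0}K_i=0\,.
$$
Expanding this expresses $\prod_{i\in I}K_i$ through products over proper subsets of $I$. Induction on $\#I$ completes the proof.\qed

\subsection{Proofs of Theorems~\ref{T1}(i) and \ref{T2}(ii)}

Define $S'(\Lambda,T)$ in the same way as $S(\Lambda,T)$, but with the condition $\Pi_T(\lambda)\le2$.

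\begin{lemma}\label{tail}
There is a constant $C=C(d)$ such that, for $L:=\log T\ge e$ and $u\ge1$,
$$
m\big\{\Lambda\in X:\ S'(\Lambda,T)>CL^{d-1}(\log L+u)\big\}\ \ll_d\ 1/u\,.
$$
\end{lemma}

\begin{proof}
If $\Pi_T(\xi)\le2$, then $|\xi_i|\le2T^{d-1}$ for all $i$. Integrating first in $\xi_d$, we find that
\begin{equation}\label{volume}
\vol\{\xi:\Pi_T(\xi)\le x\}\ll xL^{d-1}\qquad(0<x\le2)\,.
\end{equation}
Let $\theta:=L^{1-d}/u$. By \eqref{var2} and \eqref{volume}, the lattices containing a non-zero vector with $\Pi_T\le\theta$ have measure $O(1/u)$.

For every other lattice, $S'=\sum_{\lambda\ne0}f(\lambda)$, where $f:=1/\Pi_T$ on $\{\theta<\Pi_T\le2\}$ and $f:=0$ elsewhere. By \eqref{volume},
$$
\int f\ll L^{d-1}(\log L+\log u)\qquad\text{and}\qquad\int f^2\ll L^{d-1}/\theta=uL^{2d-2}\,.
$$
By \eqref{var2} and Chebyshev's inequality, $\sum_{\lambda\neq0} f(\lambda)$ exceeds $\int f+uL^{d-1}$ only on a set of measure $O(1/u)$.
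\end{proof}

Let $T_j:=\exp(e^j)$. Take $u=j$ in Lemma~\ref{tail}. The set $J(\Lambda)$ of those $j$ for which
\begin{equation}\label{typ}
S'(\Lambda,T_j)\le2Cj\,e^{j(d-1)}
\end{equation}
fails then satisfies $\int_X\sum_{j\in J(\Lambda)}j^{-1}\,dm\ll\sum j^{-2}<\infty$. So $\sum_{j\in J(\Lambda)}1/j<\infty$ for almost every $\Lambda$.

Now suppose that \eqref{sum} converges. Then $j=o(\varphi(j-2))$, because $\varphi$ is monotonic. Take $u=\max\{1,\varphi(j-2)/n\}$ for each $n\in\N$ and apply the Borel--Cantelli Lemma. For almost every $\Lambda$ this gives
\begin{equation}\label{conv}
S'(\Lambda,T_j)=o\big(e^{j(d-1)}\varphi(j-2)\big)\,.
\end{equation}
Let $X_0$ be the full measure set on which the first of these conclusions holds and, when \eqref{sum} converges, so does the second.

Let $T$ be large and let $j:=\lfloor\log\log T\rfloor+2$. Then $T<T_{j-1}$, and so $2T\operatorname{diam}P\le T_j$. Theorem~\ref{T3} gives
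$$
R_\rho^+(T)\ll(\log T)^{d-1}+\sum_{A\in\cA}S(A\rho\Gamma^*,T_j)\,.
$$
Split each sum $S$ into $d!$ parts according to the order of the moduli of the coordinates. After permuting the rows of $A$, and changing the sign of one if necessary, a given part involves only vectors $\xi\in A\rho\Gamma^*$ with $|\xi_1|\le\dots\le|\xi_d|$, where $A\in\SL_d(\R)$.

By Lemma~\ref{transfer}, for almost every $\rho$ there is $b\in U$ with $\Lambda:=bA\rho\Gamma^*\in X_0$. By \eqref{distort}, we have $\Pi_{T_j}(b\xi)\le2\Pi_{T_j}(\xi)$. So the part in question is at most $2S'(\Lambda,T_j)$, for every $j$.

There are finitely many parts, $e^j\asymp\log T$, and $\varphi(j-2)\le\varphi(\log\log T)$. Hence \eqref{conv} yields Theorem~\ref{T1}(i). Likewise \eqref{typ} yields Theorem~\ref{T2}(ii), with $J_\rho$ the union of the finitely many sets $\N\cap(J(\Lambda)-2)$.\qed

\section{The Fourier transform of $P$ near a flag}

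\subsection{The flag formula}

A \emph{flag at a vertex $v$} is a chain of faces $\ff=(\{v\}=F_0\subset F_1\subset\dots\subset F_d=P)$ with $\dim F_k=k$. Let $n_k$ be the outer unit normal to $F_{k-1}$ within $F_k$. Then $n_1,\dots,n_k$ is an orthonormal basis of the linear space parallel to $F_k$. We call $\xi_k:=\xi\cdot n_k$ the \emph{coordinates of $\ff$}. Two flags are \emph{parallel} if their faces of each dimension are parallel.

The divergence theorem on a face $F$ gives
$$
\int_Fe(\xi\cdot z)\,dz=\sum_{F'}\frac{\xi\cdot n_{F'}}{2\pi i\,|\pi_F\xi|^2}\int_{F'}e(\xi\cdot z)\,dz\,.
$$
Here $F'$ runs over the facets of $F$, with outer normals $n_{F'}$, and $\pi_F$ is the orthogonal projection onto the linear space parallel to $F$. Iterating, we get a well known formula (see \cite{DLR}). If $\xi$ is not orthogonal to any edge of $P$, then for $t>0$
\begin{equation}\label{flag}
\int_{tP}e(\xi\cdot z)\,dz=(2\pi i)^{-d}\sum_vc_v(\xi)\,e(t\,\xi\cdot v)\,,
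\end{equation}
where $v$ runs over the vertices and
$$
c_v:=\sum_{\ff\text{ at }v}q_\ff\,,\qquad q_\ff(\xi):=\prod_{k=1}^d\frac{\xi\cdot n_k}{|\pi_{F_k}\xi|^2}\,.
$$
The functions $q_\ff$ are homogeneous of degree $-d$ and satisfy
\begin{equation}\label{qbound}
|q_\ff(\xi)|\le\prod_{k=1}^d|\pi_{F_k}\xi|^{-1}\,.
\end{equation}
In the coordinates of a given flag, define the cone
$$
\cC_\delta:=\big\{\xi\in\R^d:\ 0<|\xi_k|\le\delta|\xi_{k+1}|\ \ (1\le k<d)\big\}\,.
$$

\begin{lemma}\label{cone}
Let $\ff$ be a flag at $v$, and use its coordinates. For small $\delta>0$ and $\xi\in\cC_\delta$,
$$
|c_v(\xi)|=\frac{1+O(\delta)}{\Nm(\xi)}\qquad\text{and}\qquad c_{v'}(\xi)\ll\frac1{\Nm(\xi)}\quad\text{for every vertex $v'$}.
$$
If no flag at $v'$ is parallel to $\ff$, then $c_{v'}(\xi)\ll\delta/\Nm(\xi)$.
\end{lemma}

\begin{proof}
A flag parallel to $\ff$ has normals $\pm n_k$, so it contributes $\pm(1+O(\delta))/\Nm(\xi)$. A face through a given vertex is determined by its direction. Hence there is at most one such flag at each vertex.

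Now let $\ff'=(F'_k)$ be any other flag. The space parallel to $F_k'$ contains a unit vector whose last non-zero coordinate has index $j\ge k$. If $F'_k$ is not parallel to $F_k$, we can take $j>k$. For small $\delta$ it follows that $|\pi_{F'_k}\xi|\gg|\xi_j|$. By \eqref{qbound}, we get $q_{\ff'}(\xi)\ll\delta/\Nm(\xi)$.
\end{proof}

\subsection{Choosing the vertex and the flag}

Two vertices on a line through the origin can produce the same frequency in \eqref{flag}. The following choice will keep their contributions from cancelling.

\begin{lemma}\label{choice}
There are a vertex $v$ and a flag $\ff$ at $v$ for which one of the following holds.
\begin{itemize}
\item[{\rm(a)}] There is no vertex $-\kappa v$ with $0<\kappa\le1$.
\item[{\rm(b)}] $-v$ is a vertex and no flag at $-v$ is parallel to $\ff$.
\item[{\rm(c)}] $-v$ is a vertex and $c_{-v}(-\xi)=c_v(\xi)$ identically.
\end{itemize}
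\end{lemma}

\begin{proof}
Take any vertex $v$. As the origin is interior, the line $\R v$ contains at most one other vertex, which has the form $-\kappa v$ with $\kappa>0$. If there is none, then (a) holds. Otherwise, on exchanging the two vertices, we may assume that $\kappa\ge1$. Then (a) holds unless $\kappa=1$.

So let $\kappa=1$. Suppose that some facet through one of $\pm v$ is parallel to no facet through the other. Call the former vertex $v$ and choose a flag at $v$ containing this facet. Then (b) holds.

If there is no such facet, then $P$ and $-P$ have the same facet hyperplanes through $v$. Both polytopes contain the origin in their interior, so they have the same tangent cone at $v$. Now $c_v$ depends only on this cone, and $c_{-v}(-\xi)$ is the function $c_v(\xi)$ formed for $-P$. Hence (c) holds.
\end{proof}

We fix this $v$ and this $\ff$ for the rest of the paper. Applying an orthogonal map to both $P$ and $\Gamma$ only conjugates $\rho$, so we may assume that the coordinates of $\ff$ are the standard ones. We also fix $\delta\le1/2$ so small that Lemma~\ref{cone} applies and, on $\cC_\delta$,
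\begin{equation}\label{size}
|c_v(\xi)|\ge\frac3{4\Nm(\xi)}\,,\qquad\text{and in case (b)}\qquad|c_{-v}(\xi)|\le\frac1{4\Nm(\xi)}\,.
\end{equation}

\section{Isolating a frequency}\label{isolate}

From here on $\Lambda:=\Gamma^*$, and $Q$ denotes a large integer. Implied constants may depend on $P$ and $\Gamma$. They depend on $\rho$ only where indicated.

\subsection{Generic rotations}

\begin{lemma}\label{generic}
There is a constant $\nu=\nu(d)\ge3(d^2+d)+2$ such that almost every $\rho$ has the following properties.
\begin{itemize}
\item[{\rm(G1)}] Let $u$ be a unit facet normal or a unit edge direction of $P$. Then $\xi\cdot u\ne0$ for all non-zero $\xi\in\rho\Gamma\cup\rho\Lambda$, and $|\xi\cdot u|\ge|\xi|^{-d}$ for all but finitely many of them.
\item[{\rm(G2)}] For all large $Q$, all vertices $v'$ and all $\xi,\mu\in\rho\Lambda$ of length at most $Q^3$,
$$
\|\xi v'^\top-\mu v^\top\|\ge Q^{-3}\quad\Longrightarrow\quad|\xi\cdot v'-\mu\cdot v|\ge Q^{-\nu/2}\,.
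$$
\item[{\rm(G3)}] For all large $Q$ and all vertices $v'$,
$$
\sum_{\substack{\xi\in\rho\Lambda,\ |\xi|>Q^3\\ |\xi\cdot v'|\le|\xi|^{1/2}}}|c_{v'}(\xi)|\ \le\ Q^{-1}\,.
$$
\end{itemize}
\end{lemma}

\begin{proof}
(G1). For fixed $z\ne0$, the vector $\rho z$ is uniformly distributed on a sphere. So $\rho z\cdot u=0$ has probability zero, and $|\rho z\cdot u|<|z|^{-d}$ has probability $O(|z|^{-d-1})$. The latter is summable over a lattice, and the Borel--Cantelli Lemma applies.

(G2). Write $\xi=\rho\lambda'$, $\mu=\rho\lambda$ and $D:=\lambda'v'^\top-\lambda v^\top$. Then $\|\xi v'^\top-\mu v^\top\|=\|D\|$ and $\xi\cdot v'-\mu\cdot v=\tr(\rho D)$. Since $d\ge3$, Schur orthogonality gives $\int\tr(\rho D)^2\,d\rho=\|D\|^2/d$.

In Euler angles, Haar measure has bounded density and $\tr(\rho D)$ is a trigonometric polynomial of bounded degree. The Remez inequality in several variables \cite{BG} states that, on a fixed cube, a polynomial of bounded degree is below $\ve$ times its maximum modulus only on a set of measure $O(\ve^\gamma)$, for some $\gamma>0$. The half-angle substitution carries this over to trigonometric polynomials. Hence $|\tr(\rho D)|<\ve\|D\|$ has probability $O(\ve^{\gamma})$, with $\gamma=\gamma(d)>0$.

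There are $O(Q^{6d})$ choices of $(\lambda,\lambda',v')$. So (G2) fails for a given $Q$ with probability $O(Q^{6d+\gamma(3-\nu/2)})$. This is summable when $\nu$ is large.

(G3). Fix a flag $\ff'$ at $v'$ and, for this argument only, use its coordinates. The last coordinate of $v'$ is the distance from the origin to a facet hyperplane, and so is non-zero. For $Y\ge2$, let $g_Y(\xi):=|q_{\ff'}(\xi)|$ if
$$
|\xi_1|\ge Y^{-d-1}|\xi|\qquad\text{and}\qquad|\xi\cdot v'|\le Y^{-1/2}|\xi|\,,
$$
and let $g_Y(\xi):=0$ otherwise. On the shell $1\le|\xi|\le2$, estimate \eqref{qbound} gives
$$
g_Y(\xi)\le\prod_{k=1}^{d-1}\max\{|\xi_k|,Y^{-d-1}\}^{-1}\,.
$$
Given $\xi_1,\dots,\xi_{d-1}$, the second condition confines $\xi_d$ to an interval of length $O(Y^{-1/2})$. So the integral of $g_Y$ over the shell is $O(Y^{-1/2}(\log Y)^{d-1})$. By homogeneity, for $|\lambda|=Y$,
$$
\int g_Y(\rho\lambda)\,d\rho\ll Y^{-d-1/2}(\log Y)^{d-1}\,.
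$$
Therefore the series $\sum|\lambda|^{1/3}g_{|\lambda|}(\rho\lambda)$, taken over $\lambda\in\Lambda$ with $|\lambda|\ge2$, has finite integral and converges for almost every $\rho$. It follows that the sum of $g_{|\lambda|}(\rho\lambda)$ over $|\lambda|>Q^3$ is $o(Q^{-1})$. By (G1), the first condition in the definition of $g_{|\lambda|}$ holds for all large $\lambda$. Summing over the flags at $v'$ gives (G3).
\end{proof}

We call $\rho$ \emph{generic} if it satisfies (G1)--(G3).

\subsection{The coefficients of the remainder}

Fix a generic $\rho$, and put
$$
T:=Q^\nu\qquad\text{and}\qquad\eta:=T^{-d-1}\,.
$$
Let $\beta$ be a smooth even probability density supported in the unit ball, and set
$$
\widetilde E(t,y):=\int E_\rho(t,y+\eta z)\beta(z)\,dz\,.
$$
Let $t\le T$. If two distinct points of $\rho\Gamma$ lie within $\eta$ of the same facet of $tP+y$, with normal $u$, then their difference $z$ satisfies $|z|\ll T$ and $|z\cdot u|\le2\eta$. For large $Q$ this contradicts (G1). Hence
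\begin{equation}\label{smooth}
\widetilde E(t,y)=E_\rho(t,y)+O(1)\qquad(1\le t\le T,\ y\in\R^d)\,.
\end{equation}

Let $w$ be a smooth probability density supported in $[\frac12,1]$. For a function $g$ of $t$, write $\langle g\rangle:=\int g(T\tau)w(\tau)\,d\tau$. For $\mu\in\rho\Lambda$, define
$$
a_y(\mu):=\big\langle\,\widetilde E(t,y)\,e(-t\,\mu\cdot v)\,\big\rangle\,.
$$

\begin{lemma}\label{coeff}
Let $\rho$ be generic and let $Q$ be large in terms of $\rho$. Then for every $y\in\R^d$ we have $a_y(0)\ll Q^{-1}$ and
\begin{equation}\label{upper}
a_y(\mu)\ll\frac1{\Nm(\mu)}+\frac1Q\qquad(\mu\in\rho\Lambda\cap\cC_\delta,\ |\mu|\le Q)\,.
\end{equation}
If moreover $\mu$ is primitive and $|\mu|\le Q/2$, then
\begin{equation}\label{lower}
\max\{|a_y(\mu)|,|a_y(2\mu)|\}\ge\frac{c_0}{\Nm(\mu)}-O(Q^{-1})\,,
\end{equation}
where $c_0>0$ depends only on $d$.
\end{lemma}

\begin{proof}
By (G1) and \eqref{qbound}, we have $c_{v'}(\xi)\ll_\rho|\xi|^{d^2}$ on $\rho\Lambda\setminus\{0\}$. Poisson summation and \eqref{flag} give the absolutely convergent expansion
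\begin{equation}\label{expansion}
(2\pi i)^d\,a_y(\mu)=\sum_{v'}\ \sum_{\xi\in\rho\Lambda\setminus\{0\}}\widehat\beta(\eta\xi)\,e(\xi\cdot y)\,c_{v'}(\xi)\,\widehat w\big(T(\xi\cdot v'-\mu\cdot v)\big)\,.
\end{equation}
Let $|\mu|\le Q$. Call the pair $(\xi,v')$ \emph{resonant} if $\|\xi v'^\top-\mu v^\top\|<Q^{-3}$. We first bound the non-resonant terms.

\noindent\textbf{Case (1):} $|\xi|\le Q^3$. By (G2), the argument of $\widehat w$ has modulus at least $T^{1/2}$, so this factor is $O(T^{-1})$. The total is $O_\rho(Q^{3(d^2+d)}T^{-1})=O_\rho(Q^{-2})$.

\noindent\textbf{Case (2):} $|\xi|>Q^3$ and $|\xi\cdot v'|>|\xi|^{1/2}$. Since $\mu\cdot v\ll Q$, the argument of $\widehat w$ has modulus at least $T|\xi|^{1/2}/2$. By the rapid decay of $\widehat w$, the total is $O_\rho(T^{-1})$.

\noindent\textbf{Case (3):} $|\xi|>Q^3$ and $|\xi\cdot v'|\le|\xi|^{1/2}$. By (G3), the total is $O(Q^{-1})$.

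Thus for large $Q$ the non-resonant terms contribute $O(Q^{-1})$. If $\mu=0$, there are no other terms.

Now let $\mu\in\cC_\delta$. We list the resonant pairs. If $v'\notin\R v$, then $\|\xi v'^\top-\mu v^\top\|\gg|\xi|\gg1$, so there are none. If $v'=v$, then resonance means that $\xi=\mu$.

If $v'=-\kappa v$, then resonance implies that $|\kappa\xi+\mu|\ll Q^{-3}$, which holds for at most one $\xi$. For that $\xi$ we have $|\xi\wedge\mu|\ll Q^{-2}$. Non-zero exterior products of vectors of $\rho\Lambda$ are bounded away from zero. Hence $\xi=-\theta\mu$ with $\theta=1/\kappa+O(Q^{-3})$, and $|c_{v'}(\xi)|=\theta^{-d}|c_{v'}(\mu)|$.

So there are at most two resonant terms. By Lemma~\ref{cone} each is $O(1/\Nm(\mu))$, which proves \eqref{upper}.

Finally let $\mu$ be primitive. Note that $\widehat\beta(\eta\xi)\in[\frac12,1]$ for $|\xi|\le Q$. We go through the alternatives of Lemma~\ref{choice}.

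In case (a), a second resonant pair would have $0<\theta<1$, which is impossible for a primitive $\mu$. So the only resonant pair is $(\mu,v)$. In case (b), the resonant pairs are $(\mu,v)$ and $(-\mu,-v)$. In both cases \eqref{size} gives \eqref{lower}.

In case (c), for $n\in\{1,2\}$, the resonant terms of $(2\pi i)^da_y(n\mu)$ add up to
$$
2n^{-d}\,\widehat\beta(\eta n\mu)\,c_v(\mu)\cos(2\pi n\,\mu\cdot y)\,.
$$
Since $\max\{|\cos x|,|\cos2x|\}\ge\frac12$ for all $x$, we again obtain \eqref{lower}.
\end{proof}

\subsection{Bringing many frequencies into phase}

Say that a family of vectors is \emph{$Z$-separated} if, for each $k$, the moduli of the $k$-th coordinates of any two of them differ by a factor of at least $Z$.

\begin{proposition}\label{riesz}
There are constants $c,Z_0>0$ with the following property. Let $\rho$ be generic and let $Q$ be large in terms of $\rho$. Let $\lambda_1,\dots,\lambda_M\in\rho\Lambda\cap\cC_{\delta/8}$ be primitive vectors of length at most $Q/8$. Suppose that they are $Z$-separated, where $\max\{Z_0,4^M\}\le Z\le Q$. Then
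$$
R_\rho^-(Q^\nu)\ \ge\ c\sum_{i=1}^M\frac1{\Nm(\lambda_i)}-O(1)\,.
$$
\end{proposition}

\begin{proof}
Denote the sum on the right by $\Sigma$, and fix $y\in\R^d$. For each $i$, choose $\mu_i\in\{\lambda_i,2\lambda_i\}$ so as to maximise $|a_y(\mu_i)|$, and let $\theta_i$ be the argument of $a_y(\mu_i)$.

For non-zero $\epsilon\in\{0,\pm1\}^M$, put $\mu_\epsilon:=\sum\epsilon_i\mu_i$. Let $x_k$ be the largest modulus of the $k$-th coordinate of a vector $\lambda_i$ with $\epsilon_i\ne0$. Taking $Z_0\ge5$, separation gives
$$
x_k/2\le|(\mu_\epsilon)_k|\le3x_k\qquad(1\le k\le d)\,.
$$
Since $x_k\le\frac\delta8x_{k+1}$ and $x_d\le Q/8$, it follows that $\mu_\epsilon\in\cC_\delta$ and $|\mu_\epsilon|\le Q$.

Suppose that $\epsilon$ has at least two non-zero entries. Then one of the vectors $\lambda_i$ involved has first coordinate at most $x_1/Z$ in modulus. For this vector $\Nm(\mu_\epsilon)\ge2^{-d}Z\Nm(\lambda_i)$. So \eqref{upper} gives
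\begin{equation}\label{higher}
a_y(\mu_\epsilon)\ll\Sigma/Z+1/Q\,.
\end{equation}

Consider the Riesz product
$$
\Psi(t):=\prod_{i=1}^M\big(1+\cos(2\pi t\,\mu_i\cdot v+\theta_i)\big)\ \ge\ 0\,.
$$
Its expansion consists of the constant $1$ and the exponentials $e(-t\,\mu_\epsilon\cdot v)$, with coefficients of modulus at most $1$. Note that $3^M\le Z^{4/5}\le Q$. By (G2), applied with $\mu=0$, we have $|\mu_\epsilon\cdot v|\ge T^{-1/2}$. Therefore $\langle\Psi\rangle=1+O(3^M/T)\le2$.

Since $\widetilde E$ is real, the terms of $\langle\widetilde E\,\Psi\rangle$ in which $\epsilon$ has one non-zero entry add up to $\sum_i|a_y(\mu_i)|$. By Lemma~\ref{coeff} and \eqref{higher},
$$
\langle\widetilde E(\cdot,y)\,\Psi\rangle\ \ge\ c_0\Sigma-O(Z^{-1/5}\Sigma)-O(1)\ \ge\ \tfrac12c_0\Sigma-O(1)\,,
$$
provided that $Z_0$ is large. As $\Psi\ge0$, the left hand side is at most $2\sup_{T/2\le t\le T}|\widetilde E(t,y)|$. By \eqref{smooth} and the uniformity in $y$, the proposition follows with $c=c_0/4$.
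\end{proof}

\section{Establishing the lower bounds}

It remains to find vectors to which Proposition~\ref{riesz} applies. We first find them in a typical lattice of $X$ and then use Lemma~\ref{transfer} with $A$ the identity. The following consequence of \eqref{distort} will be used twice. If $b\in U$ and $\xi\in b\rho\Lambda\cap\cC_{\delta/16}$ is primitive, then $\lambda:=b^{-1}\xi$ is primitive in $\rho\Lambda$ and
\begin{equation}\label{back}
\lambda\in\cC_{\delta/8}\,,\qquad\Nm(\lambda)\le2\Nm(\xi)\,,\qquad|\lambda|\le4|\xi_d|\,.
\end{equation}
Moreover, $b^{-1}$ takes a $2Z$-separated family of such vectors to a $Z$-separated family.

On the positive orthant we use the coordinates $x:=\Nm(\xi)$ and $s_k:=\log\xi_k$ for $2\le k\le d$. In these coordinates Lebesgue measure is $dx\,ds_2\cdots ds_d$. For $s>0$, let
$$
I_k(s):=\Big[\frac{(2k-2)s}{2d},\ \frac{(2k-1)s}{2d}\Big]\,.
$$

\subsection{Proof of Theorem~\ref{T1}(ii)}

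Kleinbock and Margulis \cite{KM} proved a zero--one law for the existence of vectors of small norm in a typical lattice. We need such vectors inside the cone $\cC_{\delta/16}$, and obtain them by the variance argument of \cite{Schmidt}.

Fix $n\in\N$. Let $\Omega$ be the set of $\xi$ in the positive orthant such that, with $s:=s_d$,
$$
s\ge s_0\,,\qquad s_k\in I_k(s)\quad(2\le k\le d-1)\,,\qquad x\le\frac1{n\,\Phi(e^{2\nu s})}\,.
$$
If $s_0$ is large, then $\Omega\subset\cC_{\delta/16}$. Since \eqref{sum} diverges,
$$
\vol\Omega\ \gg\ \frac1n\int_{s_0}^\infty\frac{s^{d-2}\,ds}{\Phi(e^{2\nu s})}\ \gg\ \frac1n\int_{s_0}^\infty\frac{ds}{s\,\varphi(\log(2\nu s))}=\infty\,.
$$
Apply \eqref{siegel}, \eqref{var} and Chebyshev's inequality to subsets of $\Omega$ whose volumes are finite and tend to infinity. This shows that almost every lattice has infinitely many primitive vectors in $\Omega$. By Lemma~\ref{transfer}, for almost every $\rho$ the same is true of $b\rho\Lambda$ for some $b\in U$. Along these vectors $s\to\infty$.

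We may assume that $\rho$ is generic. Take one of these vectors with $s$ large, and let $Q:=\lceil32e^s\rceil$. Then $Q^\nu\le e^{2\nu s}$. By \eqref{back} and Proposition~\ref{riesz}, with $M=1$ and $Z=Q$,
$$
R_\rho^-(Q^\nu)\ \ge\ \tfrac12\,c\,n\,\Phi(Q^\nu)-O(1)\,.
$$
Hence $\limsup R_\rho^-(T)/\Phi(T)\ge cn/2$ for almost every $\rho$. As $n$ is arbitrary, the proof is complete.\qed

\subsection{Proof of Theorem~\ref{T2}(i)}

For $j\in\N$, put $L:=e^j$. Let $\Omega_j$ be the set of $\xi$ in the positive orthant with
$$
s_k\in I_k(L)\quad(2\le k\le d)\qquad\text{and}\qquad L^{1-d}\le x\le L^{1-d+1/5}\,.
$$
For large $j$ we have $\Omega_j\subset\cC_{\delta/16}$. Also $\vol\Omega_j\le L^{1/5}$.

\begin{lemma}\label{many}
For almost every lattice in $X$ and all large $j$, the set $\Xi_j$ of its primitive vectors in $\Omega_j$ has the following properties:
\begin{itemize}
\item[{\rm(1)}] $\sum_{\xi\in\Xi_j}1/\Nm(\xi)\gg_d jL^{d-1}$;
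\item[{\rm(2)}] $\#\Xi_j\le L^{1/4}$;
\item[{\rm(3)}] $\Xi_j$ is $e^{\sqrt L}$-separated.
\end{itemize}
\end{lemma}

\begin{proof}
By the Borel--Cantelli Lemma, it suffices to show that each property fails with a probability that is summable in $j$.

Let $f:=1/\Nm$ on $\Omega_j$ and $f:=0$ elsewhere. Then
$$
\int f=\frac j5\Big(\frac L{2d}\Big)^{d-1}\qquad\text{and}\qquad\int f^2\le L^{2d-2}\,.
$$
By \eqref{siegel}, \eqref{var} and Chebyshev's inequality, the sum in (1) is below half of its mean with probability $O(j^{-2})$.

By \eqref{siegel} and Markov's inequality, (2) fails with probability $O(L^{-1/20})$.

For (3), fix $k$ and $\xi\in\Omega_j$. Consider the $\xi'\in\Omega_j$ with $|\log\xi_k'-\log\xi_k|<\sqrt L$. When the other variables are fixed, this condition confines $s'_k$ to an interval of length $2\sqrt L$. (If $k=1$ it confines $s'_d$ instead, since $\log\xi_1'=\log x'-s_2'-\dots-s_d'$.) So these $\xi'$ fill a proportion $O(L^{-1/2})$ of $\Omega_j$. By \eqref{rogers}, the expected number of offending pairs in $\Xi_j$ is $O(L^{2/5-1/2})=O(L^{-1/10})$.
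\end{proof}

By Lemmas~\ref{transfer} and~\ref{generic}, almost every $\rho$ is generic and admits $b\in U$ such that Lemma~\ref{many} holds for $b\rho\Lambda$. For large $j$, put
$$
Q_j:=\lceil e^L\rceil\qquad\text{and}\qquad Z:=\tfrac12e^{\sqrt L}\,.
$$
By \eqref{back} and (3), the vectors of $b^{-1}\Xi_j$ lie in $\cC_{\delta/8}$, are $Z$-separated, and have length at most $4e^{L-L/(2d)}\le Q_j/8$. By (2), their number $M$ satisfies $\max\{Z_0,4^M\}\le Z\le Q_j$. Proposition~\ref{riesz} and (1) now give
$$
R_\rho^-(Q_j^\nu)\ \gg\ j\,e^{j(d-1)}
$$
for all large $j$, with an implied constant independent of $\rho$.

If $Q_j^\nu\le T<Q_{j+1}^\nu$, then $\log T\ll e^j$ and $\log\log T\ll j$. Since $R_\rho^-$ is non-decreasing, Theorem~\ref{T2}(i) follows.\qed

{\small
\begin{thebibliography}{99}

\bibitem{Beck} J.~Beck, \emph{Probabilistic Diophantine approximation, I. Kronecker sequences}, Ann. of Math. (2) 140 (1994), 451--502.

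\bibitem{BG} Yu.~A.~Brudnyi and M.~I.~Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR-Izv. 7 (1973), 345--356.

\bibitem{Byk} V.~A.~Bykovskii, \emph{The discrepancy of the Korobov lattice points}, Izv. Math. 76 (2012), 446--465.

\bibitem{DLR} R.~Diaz, Q.-N.~Le and S.~Robins, \emph{Fourier transforms of polytopes, solid angle sums, and discrete volume}, arXiv:1602.08593.

\bibitem{Halasz} G.~Hal\'asz, \emph{On Roth's method in the theory of irregularities of point distributions}, in: Recent Progress in Analytic Number Theory, Vol.~2, Academic Press, 1981, 79--94.

\bibitem{HL} G.~H.~Hardy and J.~E.~Littlewood, \emph{Some problems of Diophantine approximation: the lattice-points of a right-angled triangle}, Proc. London Math. Soc. (2) 20 (1922), 15--36.

\bibitem{Kesten} H.~Kesten, \emph{The discrepancy of random sequences $\{kx\}$}, Acta Arith. 10 (1964), 183--213.

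\bibitem{Kh23} A.~Khintchine, \emph{Ein Satz \"uber Kettenbr\"uche, mit arithmetischen Anwendungen}, Math. Z. 18 (1923), 289--306.

\bibitem{Kh24} A.~Khintchine, \emph{Einige S\"atze \"uber Kettenbr\"uche, mit Anwendungen auf die Theorie der Diophantischen Approximationen}, Math. Ann. 92 (1924), 115--125.

\bibitem{KM} D.~Y.~Kleinbock and G.~A.~Margulis, \emph{Logarithm laws for flows on homogeneous spaces}, Invent. Math. 138 (1999), 451--494.

\bibitem{Ostrowski} A.~Ostrowski, \emph{Bemerkungen zur Theorie der Diophantischen Approximationen}, Abh. Math. Sem. Univ. Hamburg 1 (1922), 77--98.

\bibitem{Rogers} C.~A.~Rogers, \emph{Mean values over the space of lattices}, Acta Math. 94 (1955), 249--287.

\bibitem{Schlie} S.~Schlie, \emph{On the randomized lattice-point count problem}, arXiv:2611.16769.

\bibitem{Schmidt} W.~M.~Schmidt, \emph{A metrical theorem in geometry of numbers}, Trans. Amer. Math. Soc. 95 (1960), 516--529.

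\bibitem{Siegel} C.~L.~Siegel, \emph{A mean value theorem in geometry of numbers}, Ann. of Math. (2) 46 (1945), 340--347.

\bibitem{Sk94} M.~M.~Skriganov, \emph{Constructions of uniform distributions in terms of geometry of numbers}, Algebra i Analiz 6 (1994), no.~3, 200--230.

\bibitem{Sk98} M.~M.~Skriganov, \emph{Ergodic theory on $SL(n)$, Diophantine approximations and anomalies in the lattice point problem}, Invent. Math. 132 (1998), 1--72.

\bibitem{Wu} H.~Wu, \emph{Almost sure bounds for discrepancies of linear forms on the circle}, arXiv:2111.14981.

\end{thebibliography}
}

\end{document}
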